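\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Hyp{{\mathbb H}}
\def\bfu{\mathbf{u}}
\def\bfv{\mathbf{v}}
\def\bfx{\mathbf{x}}
\def\bfy{\mathbf{y}}
\def\del{\partial}
\def\eps{\varepsilon}
\def\les{\lesssim}
\def\la{\langle}
\def\ra{\rangle}
\def\calD{{\mathcal D}}
\def\calK{{\mathcal K}}
\def\calL{{\mathcal L}}
\def\calM{{\mathcal M}}
\def\calQ{{\mathcal Q}}
\def\calT{{\mathcal T}}
\def\calW{{\mathcal W}}
\def\dist{\operatorname{dist}}
\def\disp{\operatorname{disp}}
\def\var{\operatorname{var}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[A priori bounds for critical wave maps]{A priori bounds for critical wave maps without concentration compactness}
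\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Krieger and Schlag that smooth wave maps from $\R^{1+2}$ into a hyperbolic surface are global, obey Strichartz bounds depending only on the energy, and scatter. One trilinear estimate, in a space of bounded $p$-variation with $p<2$, controls the solution on every time interval free of concentration. The stress-energy tensor and the convexity of the target bound the number of such intervals. The small energy theory is not assumed.
\end{abstract}

\maketitle

\section{Introduction and Overview}

\subsection{The main result and earlier work}

A map $\bfu$ from Minkowski space $\R^{1+2}$ to a Riemannian manifold is a wave map if it is a critical point of $\int(|\del_t\bfu|^2-|\nabla\bfu|^2)\,dtdx$. The energy
\[
E(\bfu)=\int_{\R^2}|d\bfu|^2\,dx,\qquad |d\bfu|^2:=\sum_{\alpha=0}^2|\del_\alpha\bfu|^2,
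\]
is conserved and scale invariant. The question is whether it controls the solution.

For small data this was answered by Tataru~\cite{Tat1} in a Besov space, for which he introduced the null-frame spaces, and then in the energy class by Tao~\cite{T2}, Krieger~\cite{K} and Tataru~\cite{Tat2}. Three large data theories followed. Sterbenz and Tataru~\cite{ST1,ST2} proved regularity and scattering for compact targets below the energy of the first harmonic map, leaving aside a bound in terms of the energy alone. Tao~\cite{T3} obtained such a bound for hyperbolic spaces, using the caloric gauge and minimal blowup solutions. Krieger and Schlag~\cite{KS} obtained it for the hyperbolic plane by a covariant profile decomposition and the Kenig--Merle method. All three are built on the null-frame spaces and on an induction on the energy. Candy and Herr~\cite{CH} later removed the null frames from the small Besov data theorem.

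Let $\Hyp^2=\{(\bfx,\bfy):\bfy>0\}$ carry the metric $\bfy^{-2}(d\bfx^2+d\bfy^2)$, and for a map into $\Hyp^2$ put
\[
\phi^1_\alpha=\del_\alpha\bfx/\bfy,\qquad \phi^2_\alpha=\del_\alpha\bfy/\bfy,\qquad \phi=\phi^1+i\phi^2 .
\]
For a map into a hyperbolic Riemann surface these components refer to any lift to $\Hyp^2$. Let $S(t)(f,g)$ be the free wave with data $(f,g)$. We prove the following statement, which is \cite[Theorem~1.1]{KS}.

\begin{theorem}\label{thm:main}
There is a function $K:(0,\infty)\to(0,\infty)$ for which the following holds. Let $M$ be a hyperbolic Riemann surface, and let $(\bfu_0,\bfu_1)$ be smooth data into $M$ of energy $E$, with $\bfu_0$ constant and $\bfu_1=0$ off a compact set. Then the wave map $\bfu$ with these data is smooth on $\R^{1+2}$, and
\begin{equation}\label{eq:main}
\sum_{\alpha,j}\big\||\nabla|^{-\gamma}\phi^j_\alpha\big\|_{L^p_tL^q_x}\le C_qK(E)
\end{equation}
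whenever $\frac1p+\frac1{2q}\le\frac14$, $2\le q<\infty$ and $\gamma=1-\frac1p-\frac2q$. For each of the limits $t\to\pm\infty$ there are $(f^j,g^j)\in\dot H^1\times L^2$ with
\[
\max_\alpha\|\phi^j_\alpha(t)-\del_\alpha S(t)(f^j,g^j)\|_{2}\to0,\qquad j=1,2 .
\]
If $M\hookrightarrow\R^N$ is compact, then also $\max_\alpha\|\del_\alpha\bfu(t)-\del_\alpha S(t)(f,g)\|_2\to0$ for some $\R^N$-valued $(f,g)\in\dot H^1\times L^2$.
\end{theorem}

The proof uses no null-frame spaces, bilinear restriction theorems, profile decompositions, stability theory, induction on the energy, or regularity theory of harmonic maps. We do not recover the profile decomposition or the bound in the null-frame norm which \cite{KS} obtains in addition to this theorem. As there, $K$ is not explicit.

\subsection{The equations and the tools}

By lifting we may take $M=\Hyp^2$. Fix $E\ge1$. A wave map on $I\times\R^2$ is {\em admissible} if it is smooth, has energy at most $E$, and is constant off a compact set in $x$, locally uniformly in $t$. Repeated indices $k$ are summed over $1,2$. For $a,b\in\C^3$ define four null forms by
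\[
\calQ(a,b)=(\calQ_0,\dots,\calQ_3)=(a_0b_0-a_kb_k,\ a_0b_1-a_1b_0,\ a_0b_2-a_2b_0,\ a_1b_2-a_2b_1),
\]
and let $\calD f=\calQ(\del,f)$. Thus $\calD f$ lists the space-time divergence and curl of the one-form $f$. In the frame $(\bfy\del_\bfx,\bfy\del_\bfy)$ the covariant derivative is $\del+i\phi^1$. Hence for any real function $\theta$, the fields $\psi=e^{i\theta}\phi$ and $A=\phi^1-d\theta$ of a wave map satisfy $|\psi|=|d\bfu|$ and
\begin{equation}\label{eq:system}
\calD\psi=-i\calQ(A,\psi),\qquad \del_\alpha A_\beta-\del_\beta A_\alpha=\psi_\alpha\times\psi_\beta,
\end{equation}
where $z\times z'=\operatorname{Im}(\bar zz')$.

Apart from textbook analysis we quote four facts.

\smallskip\noindent
(F1) {\em Classical local theory}~\cite{SS}. Admissible data have a unique maximal admissible evolution, with unit speed of propagation. It continues past any finite time up to which $\sup|d\bfu|$ stays bounded.

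\smallskip\noindent
(F2) {\em The improved Strichartz estimate}~\cite{KT}. Let $\hat h$ be supported in $|\xi|\sim\mu$, and let $\{P_c\}$ be a smooth partition of frequency space into squares of side $n\le\mu$. Then
\[
\Big(\sum_c\|P_ce^{\pm it|\nabla|}h\|^2_{L^4L^\infty}\Big)^{1/2}\les n^{1/2}\mu^{1/4}\|h\|_2 .
\]
(For $\mu=1$ this is the $TT^*$ argument with the kernel bound $n|t|^{-1/2}$.)

\smallskip\noindent
(F3) {\em The fractional Leibniz rule}~\cite{GO}. If $0<\gamma<1$, $1<r,a,b<\infty$ and $\frac1r=\frac1a+\frac1b$, then $\||\nabla|^\gamma(gh)\|_r\les\|g\|_\infty\||\nabla|^\gamma h\|_r+\||\nabla|^\gamma g\|_a\|h\|_b$.

\smallskip\noindent
(F4) {\em The div-curl lemma}~\cite{Mu}. If vector fields $a^n,b^n$ tend weakly to zero in $L^2$ on an open set, and $\operatorname{div}a^n$, $\operatorname{curl}b^n$ are precompact in $H^{-1}_{\rm loc}$, then $a^n\cdot b^n\to0$ as distributions.

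\subsection{The dispersed regime}

The first half of the proof bounds $\psi$ on a time interval without concentration (Proposition~\ref{prop:disp}). A theorem of this type is the main result of~\cite{ST1}, and the division into a dispersed and a concentrated regime is due to those authors. Three choices make our version short.

First, we measure the distance from free waves by $p$-variation with $p<2$. It then suffices to test the nonlinearity against piecewise free waves with $N$ pieces and to gain a power over $N^{1/2}$. Variation spaces entered dispersive equations through \cite{KoT,HHK}, and \cite{CH} showed that bilinear estimates with such a gain can replace null frames. We derive the gain from a $TT^*$ argument and the energy flux through cones, following Klainerman, Rodnianski and Tao~\cite{KRT} and \cite[Section~13]{T1}. As in~\cite{KS}, (F2) is used throughout.

Second, a small correction of the Coulomb gauge removes its high-high-low singularity. This imitates a known advantage of the caloric gauge~\cite{T3,BIKT}, but needs no heat flow.

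Third, the only term which is not small is the action of lower frequencies on higher ones, and it preserves $L^2$ norms. We treat it by a finite induction on the frequency inside a single solution. This replaces the comparison of different solutions by which frequency blocks are added in \cite{KS,ST1}.

\subsection{Counting concentrations}

The second half bounds the number of dispersed intervals. If there were very many, a selection argument in the spirit of Bourgain~\cite{B} would produce data concentrated near a point which concentrate again later. We exclude this with the monotonicity formula of Grillakis~\cite{Gr}, along the lines of~\cite{ST2}. A convex function on $\Hyp^2$, a device going back to Gordon~\cite{Go}, rules out the stationary and the self-similar scenario together.

\subsection{An outline of the paper}

Section~\ref{sec:spaces} sets up the spaces and Section~\ref{sec:gauge} the gauge. Sections~\ref{sec:bilin} and~\ref{sec:trilin} contain the multilinear estimates, and Section~\ref{sec:disp} applies them to dispersed solutions. Section~\ref{sec:count} counts the concentrations. Section~\ref{sec:end} concludes.

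\section{The spaces $U$ and $X$}\label{sec:spaces}

\subsection{Half waves}

The letters $\lambda,\mu,\nu$ denote powers of $2$. The Littlewood--Paley projection $P_\lambda$ has a real radial symbol supported in $\lambda/2\le|\xi|\le2\lambda$, and $f_\lambda=P_\lambda f$. A function {\em has frequency $\lambda$} if its spatial Fourier transform is supported in this annulus. Mixed norms are in the order $L^q_tL^r_x$.

A {\em half wave} is a function $u(t)=e^{\pm it|\nabla|}h(t)$ together with the choice of sign. We call $h$ its {\em profile}, and we call $u$ {\em free} if $h$ is constant. The {\em velocity} at frequency $\xi$ is $\omega=\mp\xi/|\xi|$, and $\ell=\ell^\pm$ is the vector multiplier $(1,-\omega)$. Conjugation reverses the sign and preserves velocities, and $\overline{\ell u}=\ell\bar u$. For an arc $\kappa\subset S^1$, let $u_\kappa$ be the sharp projection to velocities in $\kappa$.

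\begin{defi}
A {\em step wave} has profile $\sum_{j=1}^N1_{I_j}h_j$, with disjoint bounded intervals $I_j$. Its {\em size} is $(\sum_j\|h_j\|_2^2)^{1/2}$. The norm $\|u\|_U$ is the infimum of the integral of the sizes, over all representations of $u$ as an integral of step waves. The class $\calW_N$ consists of the averages of step waves with at most $N$ steps and $\max_j\|h_j\|_2\le1$.
\end{defi}

By Minkowski's inequality, estimates need only be checked on step waves. In particular $\|u\|_{L^\infty L^2}\le\|u\|_U$, and $\sum_\kappa\|u_\kappa\|_U^2\le\|u\|_U^2$ for disjoint arcs. For $u\in\calW_N$ one has $\|u\|_U\le N^{1/2}$. At frequency $\mu\ge n$, (F2) gives
\begin{equation}\label{eq:KT}
\Big\|\Big(\sum_c\|P_cu(t)\|_\infty^2\Big)^{1/2}\Big\|_{L^4_t}\les n^{1/2}\mu^{1/4}\|u\|_U,\qquad \|u\|_{L^4L^\infty}\les\mu^{3/4}\|u\|_U ,
\end{equation}
and for $u\in\calW_N$ one may replace $\|u\|_U$ here by $N^{1/4}$.

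Fix a Schwartz function $\zeta$ on $\R$ with $\int\zeta=1$ and Fourier support in $[-1,1]$. Let $u^{[d]}$ have the profile $d\zeta(d\,\cdot)*h$. Its Fourier support lies in $|\tau\mp|\xi||\le d$. Both $u^{[d]}$ and $d^{-1}(\del_t\mp i|\nabla|)u^{[d]}$ arise by averaging translates of the profile. Up to a constant factor, these operations therefore preserve $U$ and $\calW_N$. A step profile obeys $\|h-h(\cdot-s)\|_{L^qL^2}^q\les|s|\sum_j\|h_j\|_2^q$, whence
\begin{equation}\label{eq:mod}
\|u-u^{[d]}\|_{L^qL^2}+\frac1d\|(\del_t\mp i|\nabla|)u^{[d]}\|_{L^qL^2}\les
\begin{cases}d^{-1/2}\|u\|_U,&q=2,\\ (N/d)^{1/q},&u\in\calW_N,\ 1\le q\le 4.\end{cases}
\end{equation}

For $1<p_0<2$ and a Hilbert space valued $h$ on a compact interval $J$, let $\var(h)$ be the supremum of $(\sum_j\|h(t_{j+1})-h(t_j)\|^{p_0})^{1/p_0}$ over increasing sequences in $J$.

\begin{lemma}\label{lem:var}
Let $u$ be a half wave on $J$ with continuous profile $h$.

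{\rm(a)} If $\sup\|h\|_2\le a\le b$ and $\var(h)\le b$, then $1_Ju=\sum_{j\ge0}2^{1-j}a\,u_j$ with $u_j\in\calW_{N_j}$ and $N_j\les(2^jb/a)^{p_0}$. Hence $\|1_Ju\|_U\les a^{1-p_0/2}b^{p_0/2}$.

{\rm(b)} Let $p_0(1-s_0)>1$. Suppose that for every $N$ the norms of the increments of $h$ over any $N$ nonoverlapping intervals sum to at most $bN^{s_0}$. Then $\var(h)\les b$.
\end{lemma}
\begin{proof}
(a) For $j\ge1$, start a new step whenever $h$ has moved by $2^{-j}a$. This yields a step function $h^j$ within $2^{-j}a$ of $h$, with at most $1+(2^jb/a)^{p_0}$ steps. Put $h^0=0$ and sum the differences $h^{j+1}-h^j$.

(b) In any partition the $j$-th largest increment is at most $bj^{s_0-1}$.
\end{proof}

\subsection{One-forms}

A one-form $f=(f_0,f_1,f_2)$ splits orthogonally as
\[
f=\ell^+f^++\ell^-f^-+f^\circ,\qquad f^\pm=\tfrac12\ell^\pm\cdot f ,
\]
where $f^\circ$ is the divergence free part of $(f_1,f_2)$. It is obtained from $\calD_3f$ by a multiplier of order $-1$, while
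\begin{equation}\label{eq:half}
(\del_t\mp i|\nabla|)f^\pm=\tfrac12\ell^\pm\cdot\calD f .
\end{equation}
Here and below, such a dot product runs over the components $0,1,2$.

\begin{defi}
Let $f$ be a one-form of frequency $\mu$ which is $C^1$ on a compact interval $J$ with values in $L^2$. Put
\[
\|f\|_{X(J)}=\sum_\pm\|1_Jf^\pm\|_U+\|f\|_{L^\infty(J;L^2)}+\mu^{-1/4}\|\calD f\|_{L^{4/3}(J;L^2)} .
\]
\end{defi}

We extend both $f$ and $\calD f$ by zero off $J$. The norm is invariant under conjugation and spatial translation, and it scales like the energy. Interpolation gives
\begin{equation}\label{eq:curl}
\|f^\circ\|_{L^qL^2}\les\mu^{-1/q}\|f\|_X,\qquad \tfrac43\le q\le\infty .
\end{equation}
By Bernstein's inequality, \eqref{eq:KT} therefore holds for $f$ with $\|f\|_X$ on the right. Consequently
\begin{equation}\label{eq:prod}
\|P_{\le\lambda}(fG)\|_{L^rL^2}\les\mu^{1/4}\min(\mu,\lambda)^{1/2}\|f\|_X\|G\|_{L^qL^2},\qquad \tfrac1r=\tfrac1q+\tfrac14 .
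\end{equation}
For $\lambda\ge\mu$ this is H\"older's inequality. For $\lambda<\mu$, cut both factors into frequency squares of side $\lambda$. Each square interacts with $O(1)$ others, and Cauchy--Schwarz applies.

A sequence of half waves or one-forms is {\em dispersing} if it has a fixed frequency, is bounded in $U$ or $X$ respectively, and tends to zero in $L^\infty_{t,x}$. This property is preserved by smooth spatial multipliers and by the two averaging operations above. It is also preserved by $u\mapsto u_\kappa$, since $\|u_\kappa\|_\infty\les\|u_\kappa\|_4\les\|u\|_4$ at a fixed time and frequency.

\section{The gauge and its null structure}\label{sec:gauge}

Let $L\sim C_0E^2$ be a power of $2$, with $C_0$ a large absolute constant. The symbol $\calL(f,g)$ stands for a finite sum of expressions $\int f(x-y)g(x-y')\,dm(y,y')$, where $m$ has mass $O(1)$ and $f,g$ may be replaced by their components or conjugates.

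For $f\in L^2(\R^2;\C^3)$ put $f^\nu=\sum_{\mu>L\nu}f_\mu$ and
\[
\varphi^\nu=\Delta^{-1}\del_kf_k^\nu,\qquad a^\nu_\alpha=\tfrac12\varphi^\nu\times f^\nu_\alpha,\qquad \Theta(f)=\sum_\nu\Delta^{-1}\del_kP_\nu a_k^\nu .
\]
Only comparable input frequencies contribute to $P_\nu a^\nu$. By Bernstein's inequality,
\begin{equation}\label{eq:Theta}
\sum_\nu\|P_\nu a^\nu\|_2\les\sum_\nu\sum_{\mu\sim\mu'>L\nu}\frac\nu\mu\|f_\mu\|_2\|f_{\mu'}\|_2\les L^{-1}\|f\|_2^2 .
\end{equation}
So $\Theta$ comes from a real bilinear map $L^2\times L^2\to C_0(\R^2)\cap\dot H^1$ of norm $O(L^{-1})$.

\begin{lemma}\label{lem:gauge}
For every admissible wave map there is a smooth real $\theta$ such that
\begin{equation}\label{eq:theta}
\theta=\Delta^{-1}\del_k\phi^1_k-\Theta(\psi),\qquad\psi=e^{i\theta}\phi,\qquad\|\nabla\theta(t)\|_2\les E^{1/2}.
\end{equation}
In this gauge $A=\sum_{\mu_1,\mu_2}A^{\mu_1\mu_2}+\sum_\nu B_\nu$. The $A^{\mu_1\mu_2}$ are real, and
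\begin{align}
A^{\mu_1\mu_2}_\alpha&=\frac{L}{\max(\mu_1,\mu_2)}\,\calL(\psi_{\mu_1},P_{\mu_2}\psi_\alpha),\label{eq:A}\\
B_\nu&=\sum_{\mu\sim\mu',\ \mu>L\nu}\frac1{\nu\mu}P_\nu\calL(\calD\psi_\mu,\psi_{\mu'}).\label{eq:B}
\end{align}
The form $\calL$ in \eqref{eq:A} does not depend on $\alpha$.
\end{lemma}
\begin{proof}
Let $\theta_0=\Delta^{-1}\del_k\phi^1_k$ and $f=e^{i\theta_0}\phi$. Since $E/L$ is small, $\vartheta\mapsto\Theta(e^{-i\vartheta}f)$ is a contraction on $C_0(\R^2;\R)$. Its fixed point depends smoothly on $f\in L^2$ and commutes with translations. The map $(t,y)\mapsto f(t,\cdot+y)$ is smooth into $L^2$. Hence $\vartheta$ is smooth, and all its derivatives vanish at spatial infinity. Now $\theta=\theta_0-\vartheta$ satisfies \eqref{eq:theta}.

Form $\varphi^\nu$ and $a^\nu$ from $\psi$, and let $a=\sum_\nu P_\nu a^\nu$. Then $\del_k(A_k-a_k)=0$, and $A-a$ vanishes at infinity. By \eqref{eq:system},
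\[
A_\alpha=\sum_\nu P_\nu\Big[a^\nu_\alpha+\Delta^{-1}\del_k\big(\psi_k\times\psi_\alpha-\del_ka^\nu_\alpha+\del_\alpha a^\nu_k\big)\Big].
\]
Put $G_{k\alpha}=\del_k\psi^\nu_\alpha-\del_\alpha\psi^\nu_k$, which is part of $\calD\psi^\nu$, and $\chi_\alpha=\Delta^{-1}\del_kG_{k\alpha}$. Then $\del_\alpha\varphi^\nu=\psi^\nu_\alpha-\chi_\alpha$, so that
\[
\del_ka^\nu_\alpha-\del_\alpha a^\nu_k=\psi^\nu_k\times\psi^\nu_\alpha-\tfrac12\big(\chi_k\times\psi^\nu_\alpha-\chi_\alpha\times\psi_k^\nu-\varphi^\nu\times G_{k\alpha}\big).
\]
The last bracket produces \eqref{eq:B}. In what remains, the input frequencies $(\mu_1,\mu_2)$ contribute
\[
A_\alpha^{\mu_1\mu_2}=\tfrac12P_{<\nu_0}\big(\Delta^{-1}\del_kP_{\mu_1}\psi_k\times P_{\mu_2}\psi_\alpha\big)+P_{\ge\nu_0}\Delta^{-1}\del_k\big(P_{\mu_1}\psi_k\times P_{\mu_2}\psi_\alpha\big),
\]
where $\nu_0=\min(\mu_1,\mu_2)/L$. The first term vanishes unless $\mu_1\sim\mu_2$. The second lives at frequencies $\gtrsim\max(\mu_1,\mu_2)/L$. This gives \eqref{eq:A}. All series converge uniformly, because $\psi$ is smooth and compactly supported in $x$.
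\end{proof}

We use this gauge from now on. By \eqref{eq:A}, the expression $\calQ(A^{\mu_1\mu_2},\psi_{\mu_3})$ is a superposition of terms $\max(\mu_1,\mu_2)^{-1}f^1\calQ(f^2,f^3)$, where $f^j$ is a translate of $\psi_{\mu_j}$ or of its conjugate.

\section{Bilinear estimates}\label{sec:bilin}

In this section $u,v$ are half waves of either sign with frequencies $\mu_u,\mu_v$. We put $m=\min(\mu_u,\mu_v)$ and $n=\min(m,\nu)$, where $\nu=\infty$ is allowed. Unless time is fixed, $\|\cdot\|_2$ denotes the space-time norm here and in Section~\ref{sec:trilin}.

\subsection{Transverse waves}

\begin{lemma}\label{lem:trans}
Let the velocities of $u$ and $v$ lie in arcs $\kappa$ and $\kappa'$ of length $\beta$ at distance at least $4\beta$. Then
\begin{equation}\label{eq:trans}
\|P_{\le\nu}(uv)\|_2\les(n/\beta)^{1/2}\|u\|_U\|v\|_U .
\end{equation}
If $\mu_v=1$ and $T\ge1$, then
\begin{equation}\label{eq:kato}
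\|uv\|_2^2\les\beta^{-C}\Big[\min\big(T^{1/2}\|u\|^2_{L^\infty L^2},\,T^2\|u\|^2_{L^\infty_{t,x}}\big)+T^{-1/2}\|u\|_U^2\Big]\|v\|_U^2 .
\end{equation}
\end{lemma}
\begin{proof}
For \eqref{eq:trans} it suffices to treat free waves, since the squared norms add over pairs of steps. Cutting into squares as for \eqref{eq:prod}, we may confine the frequency $\xi'$ of one factor to a square of side $n$. Fix the output frequency $\xi$. Then $\xi'$ ranges in a convex set, on which the output time frequency $\tau(\xi')$ has gradient $\pm(\omega-\omega')$. Along the chord joining the midpoints of the arcs, this gradient has one sign and size $\gtrsim\beta$. Thus $\int\delta(\tau-\tau(\xi'))\,d\xi'\les n/\beta$. Plancherel and Cauchy--Schwarz give \eqref{eq:trans}.

For \eqref{eq:kato} we may take $v$ free. Choose a smooth real cutoff $b(\xi)$ which equals one on its Fourier support, and which restricts to $|\xi|\sim1$ and to velocities within $\beta$ of $\kappa'$. Let $\calK(z)$, $z=(t,x)$, be the kernel of $e^{\pm it|\nabla|}b^2$. Let $\Sigma$ be the set where $e:=\operatorname{sgn}(t)x/|x|$ lies within $2\beta$ of $\kappa'$. Stationary phase gives
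\[
|\calK(z)|\les\beta^{-C}\big(\la t\ra^{-1/2}\la|t|-|x|\ra^{-2}1_\Sigma+\la z\ra^{-10}\big).
\]
Since $|\calK|$ is even and $2|F(z)u(z')||F(z')u(z)|\le|F(z)u(z')|^2+|F(z')u(z)|^2$, we have
\[
\iint|(Fu)(z)\,\calK(z-z')\,(Fu)(z')|\,dzdz'\le\|F\|_2^2\,\sup_{z_0}\int|\calK(z)||u(z_0+z)|^2\,dz .
\]
By $TT^*$, the last supremum bounds $\|uv\|_2^2/\|v(0)\|_{L^2_x}^2$. Translate $z_0$ to the origin. The region $|t|\le T$ yields the minimum in \eqref{eq:kato}. For $|t|>T$ it suffices, after summing over steps, to show that a free $u$ satisfies
\begin{equation}\label{eq:cone}
\int(1_\Sigma|u|^2)(s\pm|x|,x)\,dx\les\beta^{-2}\|u(0)\|_{L^2_x}^2
\end{equation}
on the part of the cone $t=s\pm|x|$ where $\pm t>0$. Write $u=\del_t\Phi$ with $\Phi$ free, so that $\nabla\Phi=-\omega u$. The energy flux of $\Phi$ through the cone is $\int|\nabla\Phi+e\,\del_t\Phi|^2dx$. Hence $\|(e-\omega)u\|_{L^2(\rm cone)}\les\|u(0)\|_{L^2_x}$. Identify $\R^2$ with $\C$, and let $\omega_0$ be the midpoint of $\kappa$. On $\Sigma$ we have $|e-\omega_0|\ge\beta$, while the multiplier $\omega-\omega_0$ is at most $\beta/2$ on the Fourier support of $u$. So on $\Sigma$
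\[
u=\sum_{j\ge0}(e-\omega_0)^{-j-1}(e-\omega)\big[(\omega-\omega_0)^ju\big].
\]
Applying the flux bound to each free wave $(\omega-\omega_0)^ju$ proves \eqref{eq:cone}.
\end{proof}

We use \eqref{eq:kato} in two ways. If $u\in\calW_N$, then $T=N$ and rescaling give
\begin{equation}\label{eq:N14}
\|uv\|_2\les\beta^{-C}\mu_v^{1/2}N^{1/4}\|v\|_U .
\end{equation}
If $u,v$ are dispersing and the arcs are fixed, then taking $T$ large gives $\|uv\|_2\to0$.

\subsection{Null forms and products off the cone}

Divide $S^1$ dyadically. Call two arcs of the same length $\beta$ {\em near} if their distance is less than $4\beta$. Call them a {\em Whitney pair} if they are not near but their parents are. Each arc has $O(1)$ partners of either kind. For each $\beta$, the near pairs of length $\beta$ and the Whitney pairs of length at least $\beta$ partition $S^1\times S^1$.

\begin{lemma}\label{lem:null}
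One-forms $f,g$ of frequencies $\mu,\mu'$ satisfy
\[
\|\calQ(f,g)\|_2\les\min(\mu,\mu')^{1/2}\|f\|_X\|g\|_X .
\]
If they are dispersing, then the left-hand side tends to zero.
\end{lemma}
\begin{proof}
In a term containing $f^\circ$ or $g^\circ$, put that factor in $L^2L^2$ by \eqref{eq:curl}. Put the other in $L^\infty L^2$ and use Bernstein's inequality. In the dispersing case put it in $L^\infty_{t,x}$ instead.

The symbol of $\calQ(\ell u,\ell v)$ is a polynomial in $(\omega,\omega')$ which vanishes on the diagonal. On a Whitney pair of length $\beta$, expand it about a point of the diagonal at distance $O(\beta)$. It becomes $\beta$ times a finite sum of products of bounded multipliers. By \eqref{eq:trans} and Cauchy--Schwarz, the pairs of length $\beta$ contribute $O((\beta m)^{1/2}\|u\|_U\|v\|_U)$, which is summable in $\beta$. In the dispersing case the contribution of each pair tends to zero.
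\end{proof}

Let $\Pi_\eta$ be the sharp projection to $|\tau^2-|\xi|^2|\ge\eta$.

\begin{lemma}\label{lem:off}
Put $\Lambda=1+\mu_u\mu_v/\eta$. There is an absolute $0<\delta\le\frac1{24}$ such that
\begin{align}
\|\Pi_\eta P_{\le\nu}(uv)\|_2&\les n^{1/2}\Lambda^{1/4}\|u\|_U\|v\|_U,\label{eq:off1}\\
\|\Pi_\eta P_{\le\nu}(uv)\|_2&\les n^{1/2}\Lambda^{1/3}(\mu_v/n)^{3\delta}N^{\frac12-\delta}\|v\|_U\qquad\text{if }u\in\calW_N.\label{eq:off2}
\end{align}
If $u,v$ are dispersing and $\eta$ is fixed, then the left-hand side tends to zero.
\end{lemma}
\begin{proof}
Choose $\beta$ comparable to a small multiple of $\Lambda^{-1/2}$, and let $d=\beta^2m$. For a near pair of length $\beta$, the product $u_\kappa^{[d]}v_{\kappa'}^{[d]}$ has Fourier support in $|\tau^2-|\xi|^2|\les\beta^2\mu_u\mu_v$. So $\Pi_\eta$ annihilates it. There remain the Whitney pairs of length at least $\beta$ and, for the near pairs,
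\begin{equation}\label{eq:near}
(u_\kappa-u_\kappa^{[d]})\,v_{\kappa'}+u_\kappa^{[d]}\,(v_{\kappa'}-v_{\kappa'}^{[d]}).
\end{equation}
The Whitney pairs obey \eqref{eq:off1} by \eqref{eq:trans}. In \eqref{eq:near}, after cutting into squares of side $n$, the factor of lower frequency has Fourier support of area $O(n\beta m)$. Bernstein's inequality and \eqref{eq:mod} bound $P_{\le\nu}$ of \eqref{eq:near} by $(n\beta m/d)^{1/2}\|u_\kappa\|_U\|v_{\kappa'}\|_U$. Since $n\beta m/d=n/\beta$, summation proves \eqref{eq:off1}. In the dispersing case each Whitney pair tends to zero, and so does \eqref{eq:near}, by $L^2_{t,x}\times L^\infty_{t,x}$.

Let $u\in\calW_N$ and $\|v\|_U=1$. Use \eqref{eq:N14} on the Whitney pairs. The first term of \eqref{eq:near} is $O((N/d)^{1/4}\mu_v^{3/4})$, by $L^4L^2\times L^4L^\infty$. The second is $O(md^{-1/2})$, by $L^\infty L^2\times L^2L^2$ and Bernstein's inequality. The total is $O(n^{1/2}\Lambda^C(\mu_v/n)^{3/4}N^{1/4})$. Its geometric mean with \eqref{eq:off1}, with weights $4\delta$ and $1-4\delta$, gives \eqref{eq:off2} for small $\delta$.
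\end{proof}

\section{The trilinear estimate}\label{sec:trilin}

Let $f^1,f^2,f^3$ be one-forms on $J$ with frequencies $\mu_1,\mu_2,\mu_3$, and let $w\in\calW_N$ have frequency $\mu_4$. Write $n_1\le n_2\le n_3\le n_4$ for the four frequencies in order, and put $\mu=\max(\mu_1,\mu_2)\ge n_2$. With $f^1$ standing for any of its components, define
\[
\calT'=\mu^{-1}\mu_4^{-1/4}\big\|P_{\mu_4}\big(f^1\calQ(f^2,f^3)\big)\big\|_{L^{4/3}L^2},\qquad
\calT=\mu^{-1}\int f^1\,\calQ(f^2,f^3)\cdot\ell w\,dtdx .
\]
Both vanish unless $n_3\sim n_4$. So either $\mu\sim n_4$ or $\mu\ll\mu_3\sim\mu_4$.

\begin{prop}\label{prop:tri}
Let $\|f^j\|_{X(J)}\le1$. Then
\[
\calT'\les(n_1/n_4)^{1/4},\qquad|\calT|\les(n_1/\mu)^\delta N^{\frac12-\delta}.
\]
Moreover, consider a sequence with fixed frequencies and fixed $N$, along which either $|J|\to0$ or the $f^j$ are dispersing. Then $\calT'\to0$. If in addition $\|\calD f^j\|_{L^{4/3}L^2}\to0$ for all $j$, then $\calT\to0$.
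\end{prop}
\begin{proof}
Put $m_{ij}=\min(\mu_i,\mu_j)$ and $m=\min(\mu_2,\mu_3,\mu_4)$. Then
\begin{equation}\label{eq:arith}
m_{14}m_{23}\le n_1\mu,\qquad n_1\le m,\qquad\mu^{-1}\mu_1^{3/4}m^{1/4}\le(n_1/\mu)^{1/4}.
\end{equation}
By \eqref{eq:prod} and Lemma~\ref{lem:null},
\begin{equation}\label{eq:43}
\mu^{-1}\big\|P_{\le4\mu_4}\big(f^1\calQ(f^2,f^3)\big)\big\|_{L^{4/3}L^2}\les\mu^{-3/4}(m_{14}m_{23})^{1/2}\le\mu^{-1/4}n_1^{1/2}.
\end{equation}
This bounds $\calT'$, because $\mu\mu_4\gtrsim n_1n_4$. To bound $\calT$ we replace all four factors by gradients.

\smallskip\noindent{\em Step 1: potentials.}
Put $f^4=\ell w$, and
\[
d_1=\mu_1,\quad d_2=d_3=m,\quad d_4=mN^{-1/3},\qquad \Phi_j=\sum_\pm(\pm i|\nabla|)^{-1}(f^{j,\pm})^{[d_j]} .
\]
The components of $\del\Phi_j$, and $\mu_j\Phi_j$, are sums of half waves which are bounded in $U$ for $j\le3$, and are bounded multiples of elements of $\calW_N$ for $j=4$. Let $e_j=f^j-\del\Phi_j$. Since $d_j\le\mu_j$, the bounds \eqref{eq:mod} and \eqref{eq:curl} give
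\begin{equation}\label{eq:err}
\begin{aligned}
\|e_j\|_2&\les d_j^{-1/2},&\|\Box\Phi_j\|_2&\les d_j^{1/2}\qquad(j\le3),\\
\|e_4\|_{L^4L^2}&\les m^{-1/4}N^{1/3},\quad&\|\Box\Phi_4\|_2&\les m^{1/2}N^{1/3},
\end{aligned}
\end{equation}
where $\Box=\del_t^2-\Delta$. For $j\le3$ let $h$ be the profile of $1_Jf^{j,\pm}$. By \eqref{eq:half}, $h'$ is the sum of a function of size $O(\|\calD f^j\|_{L^{4/3}L^2})$ in $L^{4/3}L^2$ and two bounded point masses at the ends of $J$. Also $h-d\zeta(d\,\cdot)*h=\zeta_1(d\,\cdot)*h'$, with $\zeta_1$ bounded and rapidly decreasing. Hence
\begin{equation}\label{eq:err43}
\|e_j\|_{L^{4/3}L^2}\les\mu_j^{-3/4}\qquad\text{if }j\le3\text{ and }d_j=\mu_j .
\end{equation}

\smallskip\noindent{\em Step 2: the replacements.}
We replace $f^j$ by $\del\Phi_j$ in the order $j=4,1,2,3$. Each error is $O((n_1/\mu)^{1/4}N^{1/3})$, as follows.

For $j=4$, pair \eqref{eq:43} with $e_4\in L^4L^2$. For $j=1$, Bernstein's inequality bounds the error by
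\[
\mu^{-1}\|e_1\del\Phi_4\|_2\|\calQ(f^2,f^3)\|_2\les\mu^{-1}m_{14}\mu_1^{-1/2}m_{23}^{1/2}\le(n_1/\mu)^{1/2}.
\]
For $j=2,3$, put $\del\Phi_1$ in $L^4L^\infty$. If $\mu_j=m$, put $e_j$ in $L^{4/3}L^\infty$ by \eqref{eq:err43}, and the other two factors in $L^\infty L^2$. Otherwise one of those two has frequency $m$. Put it in $L^4L^\infty$, the other in $L^\infty L^2$, and $e_j$ in $L^2L^2$. Either way the error is $O(\mu^{-1}\mu_1^{3/4}m^{1/4}N^{1/4})$, and \eqref{eq:arith} applies.

\smallskip\noindent{\em Step 3: the null structure.}
We have the identities
\begin{gather}
\calQ(a,b)\cdot c=c_0\calQ_0(a,b)+b_0\calQ_0(a,c)-a_0\calQ_0(b,c),\label{eq:Gamma}\\
2\calQ_0(\del\Phi,\del\Phi')=\Box(\Phi\Phi')-\Phi'\Box\Phi-\Phi\Box\Phi' .\notag
\end{gather}
They leave two kinds of terms, with $\{a,b,c\}=\{2,3,4\}$:
\[
\calT_1=\mu^{-1}\int(\Box\Phi_a)\,\Phi_b\,\del\Phi_1\,\del_t\Phi_c,\qquad \calT_2=\mu^{-1}\int\Box(\Phi_a\Phi_b)\,\del\Phi_1\,\del_t\Phi_c .
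\]
Placing the factors in $L^2L^2$, $L^4L^\infty$, $L^4L^\infty$ and $L^\infty L^2$, we get
\[
|\calT_1|\les\mu^{-1}m^{1/2}\mu_b^{-1/4}\mu_1^{3/4}N^{1/3}\le(n_1/\mu)^{1/4}N^{1/3}.
\]

\smallskip\noindent{\em Step 4: the main term.}
In $\calT_2$, the Fourier supports of the pairs $(a,b)$ and $(1,c)$ meet only where
\[
|\tau|+|\xi|\les\nu:=\min\big(\max(\mu_a,\mu_b),\max(\mu_1,\mu_c)\big),\qquad|\tau^2-|\xi|^2|\les H:=\min(\mu_a\mu_b,\nu^2).
\]
Decompose dyadically in $|\tau^2-|\xi|^2|\sim\eta$. Apply \eqref{eq:off2} to the pair containing the index $4$, and \eqref{eq:off1} to the other. The two values of $n$ have product $O(n_1n_2)$. This is clear if the two lowest frequencies lie in different pairs, and otherwise $\nu=n_2$. Let $\mu_*$ be the frequency paired with $\mu_4$. Then
\[
|\calT_2|\les\frac{(n_1n_2)^{1/2}}{\mu}\Big(\frac{\mu_*}{n_1}\Big)^{3\delta}N^{\frac12-\delta}\sum_{\eta\les H}\Big(\frac\eta{\mu_a\mu_b}\Big)^{2/3}\Big(1+\frac{\mu_1\mu_c}\eta\Big)^{1/3}.
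\]
The sum is $O\big((H/\mu_a\mu_b)^{1/3}(1+\mu_1\mu_c/\mu_a\mu_b)^{1/3}\big)$. We claim that
\[
1+\frac{\mu_1\mu_c}{\mu_a\mu_b}\les\frac{\mu^2}{n_1n_2},\qquad\Big(\frac{\mu_*}\mu\Big)^{3\delta}\Big(\frac H{\mu_a\mu_b}\Big)^{1/3}\les1 .
\]
Both are clear if $\mu\sim n_4$. Otherwise $\mu\ll\mu_3\sim\mu_4$ and $n_1n_2=\mu_1\mu_2$. If then $c\ne2$, the first quotient is comparable to $\mu_1/\mu_2$, and $\mu_*\le\mu$. If $c=2$, that quotient is $O(1)$, and $H/\mu_a\mu_b\les(\mu/\mu_*)^2$. This proves the claim, and so
\[
|\calT_2|\les(n_1n_2/\mu^2)^{1/6}(\mu/n_1)^{3\delta}N^{\frac12-\delta}\le(n_1/\mu)^\delta N^{\frac12-\delta}.
\]

\smallskip\noindent{\em Step 5: sequences.}
If $|J|\to0$, H\"older's and Bernstein's inequalities suffice. Let the $f^j$ be dispersing. Then $\|\calQ(f^2,f^3)\|_2\to0$, which takes care of $\calT'$ and of the errors $j=4,1$ in Step~2.

Assume also that $\calD f^j\to0$. The description of $h'$ in Step~1, and \eqref{eq:mod} with $q=1$, show that each of $e_2,e_3,\Box\Phi_2,\Box\Phi_3,\Box\Phi_4$ is the sum of a term $o(1)$ in $L^{4/3}L^2$ and a term $O(1)$ in $L^1L^2$. Against the first put $\del\Phi_1$ in $L^4L^\infty$. Against the second use $\|\del\Phi_1\|_{L^\infty_{t,x}}\to0$. The product of the two remaining factors is bounded in $L^\infty L^2$. So the other errors and $\calT_1$ tend to zero. In $\calT_2$, the pair without the index $4$ tends to zero for each $\eta$ by Lemma~\ref{lem:off}, and Step~4 supplies a summable majorant.
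\end{proof}

\section{Bounds for dispersed wave maps}\label{sec:disp}

From here on implicit constants may depend on $E$. Fix $\sigma=\delta/2$, $s_0=(1-\delta)/2$, and $p_0<2$ with $p_0(1-s_0)>1$. For an admissible map and a compact interval $J$ put
\[
\disp(J)=\sup_\lambda\min\big(\lambda|J|,\ \lambda^{-1}\|\psi_\lambda\|_{L^\infty(J\times\R^2)}\big).
\]
This quantity is monotone and continuous in $J$, and $\disp(J)^2\les|J|\sup_{J\times\R^2}|\psi|$. Let $V_\lambda(J)$ be the variation on $J$ of the pair of profiles of $\psi_\lambda^\pm$, and set
\[
r_\lambda(J)=\lambda^{-1/4}\|\calD\psi_\lambda\|_{L^{4/3}(J;L^2)},\qquad S_\lambda(J)=V_\lambda(J)+\|\psi_\lambda\|_{L^\infty(J;L^2)}+r_\lambda(J).
\]
By Lemma~\ref{lem:var}, $\|\psi_\lambda\|_{X(J)}\les S_\lambda(J)$. We use the frequency envelope, in the sense of \cite{T2,Tat2},
\[
c_\lambda(t)=\sup_\mu\min\big((\mu/\lambda)^2,(\lambda/\mu)^\sigma\big)\|\psi_\mu(t)\|_2 .
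\]
It satisfies $\sum_\lambda c_\lambda^2\les1$ and $c_\mu\le\max((\lambda/\mu)^2,(\mu/\lambda)^\sigma)\,c_\lambda$. For a nonconstant map, $c_\lambda$ is comparable to $\min(\lambda^\sigma,\lambda^{-2})$, with constants depending on the map and on $t$.

\begin{prop}\label{prop:disp}
There are $\eps=\eps(E)>0$ and $K_1=K_1(E)$ such that, if $\disp(I)\le\eps$ and $t_0\in I$, then $S_\lambda(I)\le K_1c_\lambda(t_0)$ for all $\lambda$.
\end{prop}
\begin{proof}
Write $c_\lambda=c_\lambda(t_0)$. Since $\psi$ is smooth and compactly supported, $S_\lambda(I)/c_\lambda\to0$ as $\lambda\to0$ and as $\lambda\to\infty$. So $\sup_\lambda S_\lambda(J)/c_\lambda$ is continuous in $J\ni t_0$, and it is at most $1$ for $J=\{t_0\}$. We may therefore assume that
\[
S_\lambda(I)\le2K_1c_\lambda\qquad\text{for all }\lambda .
\]
Below, $o(1)$ tends to zero with $\eps$ for fixed $E$ and $K_1$, uniformly in $\lambda$, $I$ and the map.

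\smallskip\noindent{\em Step 1: summing the cubic terms.}
Consider $\calT'$ with $\mu_4=\lambda$, maximized over translates and conjugates $f^j$ of $\psi_{\mu_j}$. We claim that
\begin{equation}\label{eq:sum}
\sum_{\mu_1,\mu_2,\mu_3}\calT'=o(1)c_\lambda .
\end{equation}
Let $R=n_4/n_1$. Some $\mu_j$ with $j\le3$ is $\gtrsim\lambda$, so $c_{\mu_1}c_{\mu_2}c_{\mu_3}\les R^\sigma c_\lambda$. By Proposition~\ref{prop:tri}, each term is $O(R^{\sigma-\delta}K_1^3c_\lambda)$. There are $O(\log^3(2R))$ terms for each $R$, so it suffices to treat a fixed $R$. Such a term is $O(R^6K_1^3c_\lambda^3)$. It is also $o(1)$. Indeed, after rescaling to $\lambda=1$, either $|I|\le R\eps$ or $\|\psi_{\mu_j}\|_{L^\infty_{t,x}}\le R\eps$ for all $j$, and Proposition~\ref{prop:tri} applies. The minimum of the two bounds is $o(1)c_\lambda$.

\smallskip\noindent{\em Step 2: $r_\lambda=o(1)c_\lambda$.}
In this step $C$ is an absolute constant. By \eqref{eq:B}, Bernstein's inequality and $\|\psi\|_{L^\infty L^2}\le E^{1/2}$,
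\[
\|B_\nu\|_{L^{4/3}L^2}\le CE^{1/2}\sum_{\mu>L\nu}\mu^{-3/4}r_\mu .
\]
Together with \eqref{eq:system} and \eqref{eq:sum}, this gives
\[
r_\lambda\le o(1)c_\lambda+CE\lambda^{-1/4}\sum_\nu\min(\nu,\lambda)\sum_{\mu>L\nu}\mu^{-3/4}r_\mu .
\]
So $\bar r=\sup_\lambda r_\lambda$ satisfies $\bar r\le o(1)+CEL^{-3/4}\bar r$, whence $\bar r=o(1)$. For $\nu<\lambda/8$, the product $P_\lambda(B_\nu\psi)$ only involves frequencies $\sim\lambda$ of $\psi$. These $\nu$ therefore contribute only $O(\bar rK_1c_\lambda)$. For the other $\nu$ use $r_\mu\le\rho(\mu/\lambda)^\sigma c_\lambda$, where $\rho=\sup_\lambda r_\lambda/c_\lambda$. We obtain $\rho\le o(1)+CEL^{-1/2}\rho$. By the choice of $L$, $\rho=o(1)$.

Now \eqref{eq:B} and \eqref{eq:prod} give $\nu\|B_\nu\|_{L^1L^2}\le o(1)\sum_{\mu>\nu}(\nu/\mu)^{1/2}c_\mu^2\le o(1)c_\nu^2$. By Bernstein's inequality,
\begin{equation}\label{eq:quintic}
\sum_\nu\|P_\lambda\calQ(B_\nu,\psi)\|_{L^1L^2}\le o(1)\Big(c_\lambda\sum_{\nu<\lambda/8}c_\nu^2+\sum_{\nu\ge\lambda/8}\frac\lambda\nu c_\nu^2\Big)=o(1)c_\lambda .
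\end{equation}

\smallskip\noindent{\em Step 3: the equation at one frequency.}
Let $A^{<\lambda}$ be the sum of the $A^{\mu_1\mu_2}$ with $\mu=\max(\mu_1,\mu_2)<\lambda/16$. Define $F_\lambda$ by
\begin{equation}\label{eq:para}
\calD\psi_\lambda=-i\calQ(A^{<\lambda},\psi_\lambda)+F_\lambda .
\end{equation}
We claim that, for all $N$ and all $w\in\calW_N$ of frequency $\lambda$,
\begin{equation}\label{eq:F}
\|F_\lambda\|_{L^{4/3}L^2}=o(1)\lambda^{1/4}c_\lambda,\qquad\Big|\int_{I\times\R^2}F_\lambda\cdot\ell w\Big|\le o(1)c_\lambda N^{s_0}.
\end{equation}
The first bound follows from Steps 1 and 2. For the second, note that $F_\lambda$ consists of the terms in \eqref{eq:quintic}, the cubic terms with $\mu\ge\lambda/16$, and the commutators of $P_\lambda$ with $A^{\mu_1\mu_2}$ for $\mu<\lambda/16$. If $k$ is the kernel of $P_\lambda$, then
\[
[P_\lambda,a]g(x)=-\int_0^1\!\!\int k(y)\,y\cdot\nabla a(x-sy)\,g(x-y)\,dyds .
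\]
On $a=A^{\mu_1\mu_2}$ the gradient acts as convolution with a kernel of mass $O(\mu)$. So the commutators are superpositions of cubic terms with the extra factor $\mu/\lambda$. It thus suffices to prove \eqref{eq:sum} with $\calT'$ replaced by
\[
\min(1,\mu/\lambda)\sup_{N,w}N^{-s_0}|\calT| .
\]
The argument of Step 1 applies. Indeed $\min(1,\mu/\lambda)(n_1/\mu)^\delta\les R^{-\delta}$. For fixed $R$, large $N$ is handled by the spare factor $N^{-\delta/2}$. Each fixed $N$ is handled by the last assertion of Proposition~\ref{prop:tri}, whose hypothesis is Step~2.

\smallskip\noindent{\em Step 4: each frequency keeps its energy.}
Since $A^{<\lambda}$ is real and \eqref{eq:Gamma} is symmetric in $b,c$, the expression $\calQ(A^{<\lambda},\psi_\lambda)\cdot\bar\psi_\lambda$ is real. Hence
\[
\frac d{dt}\|\psi_\lambda\|_2^2=2\operatorname{Re}\int\calD\psi_\lambda\cdot\bar\psi_\lambda\,dx=2\operatorname{Re}\int F_\lambda\cdot\bar\psi_\lambda\,dx .
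\]
Integrate from $t_0$ to $t$. Put $\psi^\circ_\lambda$ in $L^4L^2$ by \eqref{eq:curl}, and expand $\psi_\lambda^\pm$ by Lemma~\ref{lem:var}(a) with $a=b=2K_1c_\lambda$. Since $p_0s_0<1$, \eqref{eq:F} shows that the integral is $o(1)c_\lambda^2$. Taking $\eps$ small in terms of $E$ and $K_1$, we have
\begin{equation}\label{eq:good}
\|\psi_\lambda\|_{L^\infty(I;L^2)}\le2c_\lambda,\qquad r_\lambda(I)\le c_\lambda,
\end{equation}
and \eqref{eq:F} holds with $1$ in place of $o(1)$. No constant below depends on $K_1$.

\smallskip\noindent{\em Step 5: induction on the frequency.}
Let $J\subset I$. By \eqref{eq:good} and Lemma~\ref{lem:var}(a),
\[
\|\psi_\lambda\|_{X(J)}\les c_\lambda+c_\lambda^{1-p_0/2}V_\lambda(J)^{p_0/2}\les c_\lambda+V_\lambda(J).
\]
By \eqref{eq:half} and duality in $L^2$, the sum of the norms of $N$ increments of the profile of $\psi^\pm_\lambda$ equals $\frac12\int_{J\times\R^2}\calD\psi_\lambda\cdot\ell w$ for some $w\in\calW_N$. Insert \eqref{eq:para} and apply Proposition~\ref{prop:tri} on $J$. The sum over $\mu_1,\mu_2$ is controlled by the factor $(n_1/\mu)^\delta$ and Schur's test. Lemma~\ref{lem:var}(b) yields
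\[
V_\lambda(J)\les c_\lambda+\Big(1+\sum_{\mu<\lambda}V_\mu(J)^2\Big)\big(c_\lambda+c_\lambda^{1-p_0/2}V_\lambda(J)^{p_0/2}\big).
\]
Since $p_0<2$, there is $K_0=K_0(E)$ such that
\begin{equation}\label{eq:ind}
\sum_{\mu<\lambda}V_\mu(J)^2\le2\quad\Longrightarrow\quad V_\lambda(J)\le K_0c_\lambda .
\end{equation}

Let the $j$-th block consist of those $\lambda$ for which $j-1\le K_0^2\sum_{\mu<\lambda}c_\mu^2<j$. There are $O(1)$ blocks. Suppose that $V_\mu(I)\le b_jc_\mu$ in all blocks before the $j$-th, where $b_1=0$. The sum of $V_\mu(J)^2$ over these blocks is continuous in $J$, and it is superadditive because $p_0<2$. So $I$ splits into $O(1+b_j^2)$ intervals $J$ on which this sum is at most $1$. On each of them, \eqref{eq:ind} applies successively to every $\lambda$ of the $j$-th block, since the earlier members of that block add at most $1$ to the sum. (In the first block, start from the fact that the hypothesis of \eqref{eq:ind} holds for all sufficiently small $\lambda$.) Adding over $J$, we may take $b_{j+1}=C(E)(1+b_j^2)$.

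Thus $V_\lambda(I)\le b(E)c_\lambda$ for all $\lambda$. By \eqref{eq:good}, the choice $K_1=b(E)+3$ closes the bootstrap.
\end{proof}

\begin{cor}\label{cor:global}
Let $\bfu$ be an admissible map with maximal interval of existence containing $0$. Suppose that every compact subinterval splits into at most $Z$ intervals with $\disp\le\eps$. Then $\bfu$ is global, and $S_\lambda(I)\le C(E,Z)c_\lambda(0)$ for all compact $I$. This applies with $Z=1$ if $E(\bfu)$ is sufficiently small.
\end{cor}
\begin{proof}
The bound $\|\psi_\lambda(t)\|_2\le K_1c_\lambda(t_0)$ for all $\lambda$ implies $c_\lambda(t)\le K_1c_\lambda(t_0)$. So Proposition~\ref{prop:disp} can be iterated. It follows that $\sup|d\bfu|\le C(E,Z)\sum_\lambda\lambda c_\lambda(0)<\infty$, and (F1) applies. Finally, $\disp(J)\les E(\bfu)^{1/2}$ by Bernstein's inequality.
\end{proof}

\section{Rigidity and the number of concentrations}\label{sec:count}

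The stress-energy tensor $T_{\alpha\beta}=\la\del_\alpha\bfu,\del_\beta\bfu\ra-\frac12g_{\alpha\beta}\la\del^\gamma\bfu,\del_\gamma\bfu\ra$, with $g=\operatorname{diag}(-1,1,1)$, is divergence free. Put $r=|x|$, $\del_\pm=\del_t\pm\del_r$ and $Y=t\del_t+r\del_r$, and let $\del_\perp$ be the unit angular derivative. The energy flux through an outgoing cone $t-r=\text{const}$ has density $|\del_+\bfu|^2+|\del_\perp\bfu|^2$. Its integral is at most $E$. We pass to subsequences without comment.

\subsection{Almost self-similar maps}

The negative curvature of the target is used in the following lemma.

\begin{lemma}\label{lem:rigid}
Let $\bfu^n$ be admissible on $[1,2]$, and let $\Omega=\{1<t<2,\ r<t\}$. If $|Y\bfu^n|\to0$ in $L^2_{\rm loc}(\Omega)$, then $|d\bfu^n|\to0$ in $L^2_{\rm loc}(\Omega)$.
\end{lemma}
\begin{proof}
{\em Step 1: a disc with small but definite energy.}
Suppose the conclusion fails on a compact set $\Sigma\subset\Omega$. Fix $r_0\ll\dist(\Sigma,\del\Omega)$ and a small $\eps_0>0$. There is $c>0$ such that, for a set of times of measure at least $c$, some disc of radius $r_0$ centered in $\Sigma$ carries energy at least $c$.

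Let compact sets $\Omega_n$ exhaust $\Omega$ so slowly that $h_n(t)=\int1_{\Omega_n}|Y\bfu^n|^2dx$ tends to zero in $L^1$. By the Hardy--Littlewood inequality we can choose $t_n$ among the above times so that the maximal function of $h_n$ at $t_n$ tends to zero.

At time $t_n$, start from such a disc. Whenever the concentric disc of ten times the radius carries energy more than $\eps_0$, pass to a disc of half the current radius, centered in the enlarged disc, with energy at least $\eps_0/C$. The process stops because $\bfu^n$ is smooth, and the center moves by at most $20r_0$ in total. Let $B(x_n,r_n)$ be the last disc, and put
\[
\bfv^n(t,x)=\bfu^n(t_n+r_nt,\,x_n+r_nx).
\]
At time $0$ this map has energy at least $c'>0$ in $B_1$ and at most $\eps_0$ in $B_{10}$. By the energy inequality,
\begin{equation}\label{eq:lower}
\int_Q|d\bfv^n|^2\,dtdx\ge c',\qquad Q=(-1,1)\times B_3 .
\end{equation}
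We may assume that $(t_n,x_n,r_n)$ converges. The rescaled domains tend to $\R^{1+2}$ if $r_n\to0$, and to an affine copy of $\Omega$ otherwise. On the limiting domain, the fields $Y_n=(t_n+r_nt)\del_t+(x_n+r_nx)\cdot\nabla$ converge to a timelike field $Y_*$. By the choice of $t_n$, $|Y_n\bfv^n|\to0$ in $L^2_{\rm loc}$. We will use the following elementary fact. For any nonnegative quadratic form $H$ and any vector-valued one-form $a$, locally uniformly,
\begin{equation}\label{eq:timelike}
H(a_0)+H(a_1)+H(a_2)\le C\big(H(a_1)+H(a_2)-H(a_0)\big)+C'H(a(Y_n)).
\end{equation}

\smallskip\noindent{\em Step 2: $|d\bfv^n|\to0$ in $L^1(Q)$.}
The proof of Poincar\'e's inequality by integration along segments applies to maps. So there are $q_n\in\Hyp^2$ with $\dist(\bfv^n,q_n)$ bounded in $H^1_{\rm loc}$. The function $F_n=\log\cosh\dist(\cdot,q_n)$ is smooth and $1$-Lipschitz, and its Hessian $H$ has the eigenvalues $1$ and $e^{-2F_n}$. Put $f^n=F_n(\bfv^n)$. The wave map equation gives $-\Box f^n=H(\del_1\bfv^n)+H(\del_2\bfv^n)-H(\del_t\bfv^n)$. By \eqref{eq:timelike},
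\begin{equation}\label{eq:convex}
e^{-2f^n}|d\bfv^n|^2\le-C\Box f^n+C'|Y_n\bfv^n|^2 .
\end{equation}
Let $f$ be a weak $H^1_{\rm loc}$ limit of $f^n$. Then $df\in L^\infty L^2$, $Y_*f=0$ and $-\Box f\ge0$. We claim that $\Box f=0$.

If $r_n\to0$, then $f=g(x-bt)$ with $\nabla g\in L^2(\R^2)$ and $\Delta g-(b\cdot\nabla)^2g\ge0$. Testing this measure against a cutoff to $B_R$ gives $O(\|\nabla g\|_{L^2(|x|\ge R)})$, which tends to zero as $R\to\infty$.

Otherwise, in the original coordinates, $f=g(y)$ with $y=x/t$ and $\nabla g\in L^2(B_1)$. Moreover
\[
-t^2(1-|y|^2)^{-1/2}\,\Box f=\operatorname{div}\big[(1-|y|^2)^{-1/2}(\nabla g-y\,(y\cdot\nabla g))\big].
\]
The radial component of the bracket is $(1-|y|^2)^{1/2}\del_rg$. Test against a radial cutoff which falls from $1$ to $0$ on $1-2\eta\le|y|\le1-\eta$. The result is $O(\|\nabla g\|_{L^2(|y|\ge1-2\eta)})$, which tends to zero with $\eta$.

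This proves the claim. By \eqref{eq:convex}, $e^{-2f^n}|d\bfv^n|^2\to0$ in $L^1(Q)$. Since $f^n$ and $|d\bfv^n|$ are bounded in $L^2(Q)$, it follows that $|d\bfv^n|\to0$ in measure, and then in $L^1(Q)$.

\smallskip\noindent{\em Step 3: convergence in $L^2$.}
Choose $q$, depending on $n$, with $\int_{B_{10}}\dist(\bfv^n(0,x),q)^2dx\les\eps_0$. Let $0\le\chi\le1$ be smooth, supported in $B_{10}$, and equal to $1$ on $B_5$. Geodesic contraction towards $q$ is $1$-Lipschitz. So the Cauchy data at $t=0$ of $\exp_q(\chi\exp_q^{-1}\bfv^n)$ have energy $O(\eps_0)$. For small $\eps_0$, Corollary~\ref{cor:global} applies to their evolution, which agrees with $\bfv^n$ on $Q$. Let $\psi^n$ be its gauged derivative.

We have $\|\calD\psi^n_\lambda\|_{L^{4/3}L^2}\les\lambda^{1/4}$, and $L^{4/3}_t\subset H_t^{-1/4}$. Hence $\calD\psi^n$ is bounded in $H^{-3/4}(\R^3)$ and precompact in $H^{-1}_{\rm loc}$. By Step~2, $\psi^n\rightharpoonup0$ in $L^2(Q)$. Now (F4) shows that $|\psi^n_1|^2+|\psi^n_2|^2-|\psi^n_0|^2\to0$ as distributions on $Q$. By \eqref{eq:timelike}, $|d\bfv^n|\to0$ in $L^2_{\rm loc}(Q)$. But the energy inequality gives the lower bound \eqref{eq:lower} already on $[-\frac12,\frac12]\times B_2$, a contradiction.
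\end{proof}

\subsection{Concentrated data radiate}

\begin{lemma}\label{lem:rad}
Let $\bfu^n$ be admissible on $[0,t_n]$, where $t_n\to t_*\in[0,1]$. Suppose that the energy at time $0$ in $\{1/n\le r\le n\}$ is at most $1/n$. Then, at time $t_n$, $|d\bfu^n|\to0$ in $L^2_{\rm loc}(\{r\ne t_*\})$. If $t_*>0$, then also $|\del_+\bfu^n|+|\del_\perp\bfu^n|\to0$ in $L^2_{\rm loc}(\R^2)$ at that time.
\end{lemma}
\begin{proof}
Put $\eta=1/n$. By the energy inequality, the final energy in $\{t_n+\eta\le r\le n-t_n\}$ and the flux through $\{r=t+\eta\}$ are both at most $\eta$. This settles the exterior of the cone, and also the case $t_*=0$.

Let $t_*>0$. Shift time by $2\eta$, so that the data are given at $t=2\eta$ and the cone is $r=t-\eta$. With $\varrho=(t^2-r^2)^{1/2}$, put
\[
\calM(t)=\int_{r\le t-\eta}\frac{(t+r)|\del_+\bfu^n|^2+(t-r)|\del_-\bfu^n|^2+2t|\del_\perp\bfu^n|^2}{\varrho}\,dx .
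\]
The integrand is $4T(\del_t,Y/\varrho)$, and $\del^\alpha(T_{\alpha\beta}Y^\beta/\varrho)=\varrho^{-3}|Y\bfu^n|^2$. Therefore
\[
\calM'(t)+4\int_{r\le t-\eta}\frac{|Y\bfu^n|^2}{\varrho^3}\,dx=2\int_{r=t-\eta}\frac{(t+r)|\del_+\bfu^n|^2+(t-r)|\del_\perp\bfu^n|^2}\varrho .
\]
The weights on the right are $O(\eta^{-1/2})$, so the time integral of that side is $O(\eta^{1/2})$. Also $\calM(2\eta)\les1$. Hence the integral of $t^{-3}|Y\bfu^n|^2$ over the solid cone is $O(1)$. By the pigeonhole principle there is $\tau\in[\eta^{1/2},\eta^{1/4}]$ such that the part $\tau\le t\le2\tau$ contributes $O(1/\log n)$.

Rescale this slab to $1\le t\le2$. The quantity $\calM$ is invariant under the rescaling, and Lemma~\ref{lem:rigid} applies. For fixed $s>0$, the region $t-r\ge s$ thus contributes $o(1)$ to $\int_{5/4}^{7/4}\calM\,dt$. The region $t-r\le s$ contributes $O(s^{1/2})$. For the $\del_-$ term this follows from the energy bound. For the other two terms, foliate by the cones $t-r=s'$, on which the weight is $O(s'^{-1/2})$ and the flux is at most $E$.

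Thus $\calM=o(1)$ at some time in the slab. From then on $\calM$ increases by at most $O(\eta^{1/2})$, so it is $o(1)$ at the final time. Both assertions follow.
\end{proof}

\subsection{The count}

\begin{prop}\label{prop:count}
There is $Z(E)$ such that every compact interval on which an admissible map is defined splits into at most $Z(E)$ intervals with $\disp\le\eps$.
\end{prop}
\begin{proof}
Split the interval from left to right into $J_1,\dots,J_Z$, with $\disp(J_i)=\eps$ for $i<Z$ and $\disp(J_Z)\le\eps$. For $i<Z$ there are $t_i$ in the interior of $J_i$, a point $x_i$, and a dyadic $r_i\le2|J_i|/\eps$ such that
\begin{equation}\label{eq:bubble}
r_i\,|\psi_{1/r_i}(t_i,x_i)|\ge\eps/2 .
\end{equation}
In particular $B(x_i,Cr_i)$ carries energy at least $c$ at time $t_i$, where $c$ and $C$ depend only on $E$. Suppose that $Z$ can be arbitrarily large.

\smallskip\noindent{\em Step 1: a center with many scales.}
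Let $\Sigma_0=\{t_i:i<Z\}$. Given $\Sigma_j$, of diameter $l_j$, discard its two extreme points and bisect its convex hull. Let $\Sigma_{j+1}$ consist of the remaining points in the more populated half. One of the discarded points, $t_{i(j)}$, is at distance at least $l_j/2$ from $\Sigma_{j+1}$. After $j_*\gtrsim\log Z$ steps we can still choose $T\in\Sigma_{j_*}$.

For $1\le j<j_*$, the interval $J_{i(j)}$ lies between the extreme points of $\Sigma_{j-1}$. So $d_j:=|t_{i(j)}-T|+r_{i(j)}$ satisfies $l_j/2\le d_j\les l_{j-1}$. As $l_{j+1}\le l_j/2$, it follows that $d_{j'}\les2^{j-j'}d_j$ for $j'>j$.

At time $T$, each disc $B(x_{i(j)},|t_{i(j)}-T|+Cr_{i(j)})$ carries energy at least $c$. Hence some point $y$ lies in $\gtrsim j_*$ of these discs. For a given $n$, the corresponding annuli $\{d_j/n\le|x-y|\le nd_j\}$ overlap $O(\log n)$ times. If $Z$ is large enough, one of them carries energy at most $1/n$ at time $T$.

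\smallskip\noindent{\em Step 2: the contradiction.}
Translate $(T,y)$ to the origin, rescale this $d_j$ to $1$, and reverse time if necessary. We obtain maps $\bfu^n$ as in Lemma~\ref{lem:rad}. The selected concentration becomes a triple $(t_n,x_n,r_n)$ with
\[
t_n+r_n=1,\qquad|x_n|\le t_n+Cr_n,
\]
which we may assume converges to $(t_*,x_*,r_*)$. Let $\Psi^n(x)=r_n\phi^n(t_n,x_n+r_nx)$, where $\phi^n$ denotes the frame components of $\bfu^n$. Then \eqref{eq:bubble} reads $|\int ke^{i\theta^n}\Psi^n\,dx|\ge\eps/2$, with a fixed Schwartz function $k$ and $\|\nabla\theta^n\|_2\les1$. By Rellich's theorem $ke^{i\theta^n}$ is precompact in $L^2$. So it suffices to show that $\Psi^n\rightharpoonup0$ in $L^2$.

If $r_*>0$, Lemma~\ref{lem:rad} shows that $\Psi^n\to0$ in $L^2_{\rm loc}$ off a circle or a point, which is enough. If $r_*=0$, then $t_*=1$ and $|x_*|\le1$. For $|x_*|<1$ the lemma gives $\Psi^n\to0$ in $L^2_{\rm loc}$. Otherwise rotate $x_*$ to $(1,0)$. Then $\Psi^n_2\to0$ and $\Psi^n_0+\Psi^n_1\to0$ in $L^2_{\rm loc}$. The equation $\del_1\Psi^n_2-\del_2\Psi^n_1=\Psi^n_1\times\Psi^n_2$ shows that every weak limit of $\Psi^n_1$ is independent of $x_2$. Since it lies in $L^2(\R^2)$, it vanishes.
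\end{proof}

\section{The proof of the main theorem}\label{sec:end}

By Proposition~\ref{prop:count} and Corollary~\ref{cor:global}, the solution is global and smooth, and
\begin{equation}\label{eq:final}
S_\lambda(I)\le C(E)\,c_\lambda,\qquad c_\lambda=c_\lambda(0),
\end{equation}
for every compact $I$. It remains to undo the gauge. For $0\le\gamma<1$ and $2\le q<\infty$ we have
\begin{equation}\label{eq:mult}
\||\nabla|^{-\gamma}(gf)\|_q\le C_{\gamma,q}(\|g\|_\infty+\|\nabla g\|_2)\,\||\nabla|^{-\gamma}f\|_q .
\end{equation}
Indeed, the dual statement is (F3) with $r=q'$ and $a=2/\gamma$, combined with the inequalities $\||\nabla|^\gamma g\|_{2/\gamma}\les\|g\|_\infty^{1-\gamma}\|\nabla g\|_2^\gamma$ and $\|h\|_b\les\||\nabla|^\gamma h\|_{q'}$. By interpolation, the constant can be taken to depend only on $q$ in the range $0\le\gamma\le1-2/q$.

\subsection{The space-time bounds}

By \eqref{eq:final}, \eqref{eq:KT} and Bernstein's inequality, $\|\psi_\lambda\|_{L^pL^q}\le C(E)\lambda^\gamma c_\lambda$ for $(p,q)=(\infty,2)$, $(4,\infty)$ and $(\infty,\infty)$. H\"older's inequality extends this to all exponents in the theorem. For $2\le q<\infty$, the Littlewood--Paley and Minkowski inequalities give
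\[
\||\nabla|^{-\gamma}\psi\|_{L^pL^q}\le C_q\,C(E)\Big(\sum_\lambda c_\lambda^2\Big)^{1/2}\le C_q\,C'(E).
\]
Since $\phi=e^{-i\theta}\psi$, the bound \eqref{eq:main} follows from \eqref{eq:theta} and \eqref{eq:mult}.

\subsection{Scattering}

We treat $t\to+\infty$; the other direction is the same. Constants may now depend on the solution, so that $c_\lambda\les\min(\lambda^\sigma,\lambda^{-2})$. The profiles of $\psi_\lambda^\pm$ have finite variation on $\R$, so they converge. Both $\psi^\circ_\lambda$ and its time derivative are multipliers applied to $\calD\psi_\lambda\in L^{4/3}L^2$. Hence $\|\psi^\circ_\lambda(t)\|_2\to0$. Summing over $\lambda$ by \eqref{eq:final}, we obtain a complex free wave $\Phi$ of finite energy with
\begin{equation}\label{eq:scat}
\|\psi(t)-\del\Phi(t)\|_2\to0 .
\end{equation}
Each $\del\Phi_\lambda(t)$ tends to zero uniformly, and $\sum_\lambda\lambda c_\lambda<\infty$. So $\|\phi(t)\|_\infty=\|\psi(t)\|_\infty\to0$. Moreover $\psi(t)$ is bounded in $\dot H^{-\sigma/2}$, and by \eqref{eq:mult} so is $\phi(t)$. The inequality
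\[
\|\Delta^{-1}\nabla f\|_\infty\les\sum_\lambda\min\big(\lambda^{-1}\|f\|_\infty,\ \lambda^{\sigma/2}\|f\|_{\dot H^{-\sigma/2}}\big)
\]
now shows that $\Delta^{-1}\del_k\phi^j_k(t)\to0$ uniformly for $j=1,2$. Each term in the dyadic expansion of $\Theta(\psi(t))$ tends to zero uniformly, and \eqref{eq:Theta} with \eqref{eq:final} provides a summable majorant. By \eqref{eq:theta}, $\|\theta(t)\|_\infty\to0$. So \eqref{eq:scat} holds with $\phi$ in place of $\psi$. Its real and imaginary parts are the scattering statements for $\phi^1$ and $\phi^2$.

Finally, let $\bfu_\infty=(\bfx_\infty,\bfy_\infty)$ be the value of the lift at spatial infinity. We have just seen that $\log(\bfy/\bfy_\infty)=\Delta^{-1}\del_k\phi_k^2$ tends to zero uniformly. So \eqref{eq:mult} applies with $g=\bfy$, and the same argument shows that $\bfx-\bfx_\infty=\Delta^{-1}\del_k(\bfy\phi^1_k)$ tends to zero uniformly. Let $\pi:\Hyp^2\to M\subset\R^N$ be the covering map, and put $\mathbf e_1=\bfy\del_\bfx\pi$ and $\mathbf e_2=\bfy\del_\bfy\pi$. Then
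\[
\del_\alpha(\pi\circ\bfu)=\sum_j\mathbf e_j(\bfu)\phi^j_\alpha=\del_\alpha\big(\mathbf e_1(\bfu_\infty)\operatorname{Re}\Phi+\mathbf e_2(\bfu_\infty)\operatorname{Im}\Phi\big)+o_{L^2}(1).
\]
This completes the proof of Theorem~\ref{thm:main}.\qed

\begin{thebibliography}{99}

\bibitem{BIKT} Bejenaru, I., Ionescu, A., Kenig, C., Tataru, D. {\em Global Schr\"odinger maps in dimensions $d\ge2$: small data in the critical Sobolev spaces.} Ann.\ of Math.\ 173 (2011).

\bibitem{B} Bourgain, J. {\em Global wellposedness of defocusing critical nonlinear Schr\"odinger equation in the radial case.} J.\ Amer.\ Math.\ Soc.\ 12 (1999).

\bibitem{CH} Candy, T., Herr, S. {\em On the division problem for the wave maps equation.} Ann.\ PDE 4 (2018); arXiv:1807.02066.

\bibitem{Go} Gordon, W. {\em Convex functions and harmonic maps.} Proc.\ Amer.\ Math.\ Soc.\ 33 (1972).

\bibitem{GO} Grafakos, L., Oh, S. {\em The Kato--Ponce inequality.} Comm.\ Partial Differential Equations 39 (2014).

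\bibitem{Gr} Grillakis, M. {\em On the wave map problem.} Contemp.\ Math.\ 263, Amer.\ Math.\ Soc., 2000.

\bibitem{HHK} Hadac, M., Herr, S., Koch, H. {\em Well-posedness and scattering for the KP-II equation in a critical space.} Ann.\ Inst.\ H.\ Poincar\'e Anal.\ Non Lin\'eaire 26 (2009).

\bibitem{KRT} Klainerman, S., Rodnianski, I., Tao, T. {\em A physical space approach to wave equation bilinear estimates.} J.\ Anal.\ Math.\ 87 (2002); arXiv:math/0106091.

\bibitem{KT} Klainerman, S., Tataru, D. {\em On the optimal local regularity for Yang--Mills equations in $\R^{4+1}$.} J.\ Amer.\ Math.\ Soc.\ 12 (1999).

\bibitem{KoT} Koch, H., Tataru, D. {\em Dispersive estimates for principally normal pseudodifferential operators.} Comm.\ Pure Appl.\ Math.\ 58 (2005).

\bibitem{K} Krieger, J. {\em Global regularity of wave maps from $\R^{2+1}$ to $H^2$. Small energy.} Comm.\ Math.\ Phys.\ 250 (2004).

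\bibitem{KS} Krieger, J., Schlag, W. {\em Concentration compactness for critical wave maps.} EMS Monographs in Mathematics, 2012; arXiv:0908.2474.

\bibitem{Mu} Murat, F. {\em Compacit\'e par compensation.} Ann.\ Scuola Norm.\ Sup.\ Pisa (4) 5 (1978).

\bibitem{SS} Shatah, J., Struwe, M. {\em Geometric wave equations.} Courant Lecture Notes 2, 1998.

\bibitem{ST1} Sterbenz, J., Tataru, D. {\em Energy dispersed large data wave maps in $2+1$ dimensions.} Comm.\ Math.\ Phys.\ 298 (2010); arXiv:0906.3384.

\bibitem{ST2} Sterbenz, J., Tataru, D. {\em Regularity of wave-maps in dimension $2+1$.} Comm.\ Math.\ Phys.\ 298 (2010); arXiv:0907.3148.

\bibitem{T1} Tao, T. {\em Endpoint bilinear restriction theorems for the cone, and some sharp null form estimates.} Math.\ Z.\ 238 (2001); arXiv:math/9909066.

\bibitem{T2} Tao, T. {\em Global regularity of wave maps II. Small energy in two dimensions.} Comm.\ Math.\ Phys.\ 224 (2001).

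\bibitem{T3} Tao, T. {\em Global regularity of wave maps III--VII.} Preprints, 2008--2009; see arXiv:0805.4666 and arXiv:0908.0776.

\bibitem{Tat1} Tataru, D. {\em On global existence and scattering for the wave maps equation.} Amer.\ J.\ Math.\ 123 (2001).

\bibitem{Tat2} Tataru, D. {\em Rough solutions for the wave maps equation.} Amer.\ J.\ Math.\ 127 (2005).

\end{thebibliography}
\end{document}
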